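\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{TheoremA}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{remark}[Lemma]{Remark}
\newtheorem{definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathsf d}
\newcommand{\1}{\mathbf 1}

\begin{document}

\title[Comparison and contraction for isotropic hard spheres]{Comparison and contraction for the isotropic hard--sphere Boltzmann equation via monotone energy exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider isotropic solutions of finite energy of the spatially homogeneous Boltzmann equation for hard spheres, in any dimension $n\geq 2$. We prove that the energy--conserving flow preserves the stochastic order of the speeds and does not increase the Wasserstein distance between the laws of the kinetic energy. This is a hard--sphere counterpart of Tanaka's theorem for Maxwellian molecules. At fixed energy the distance contracts exponentially fast, with constants independent of the data. We also treat solutions that do not conserve energy, and show that an initial datum and a nondecreasing, left--continuous energy profile determine exactly one isotropic solution. These results rest on a monotonicity property of a single collision, which implies as well that the Gaspard--Gilbert model of heat conduction is attractive.
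\end{abstract}

\maketitle

\section{Introduction}

The spatially homogeneous Boltzmann equation describes how binary collisions drive the velocities of a dilute gas to equilibrium. Hard spheres are its basic example, and their mathematical study goes back to Carleman's work on isotropic solutions \cite{C}. We are interested here in how a solution depends on its data.

For Maxwellian molecules, whose collision rate does not depend on the relative speed, Tanaka \cite{T} proved that the flow does not increase the quadratic Wasserstein distance (see \cite{TV} for a Fourier distance with the same property). The lack of an analogue for hard spheres is a well known obstacle, for instance in the quantitative theory of Kac's particle system. What is available is of a different nature. There are stability estimates whose constants grow with time or depend on higher moments \cite{FM,LM1,N}. There are also estimates that are uniform in time but have a H\"older or weaker modulus of continuity, obtained by combining the former with relaxation to equilibrium \cite{MM,LM2,H1}.

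A second difficulty is that hard--sphere solutions are not unique. They are unique among solutions with constant energy \cite{MW,Lu,LM1}, but there are others whose energy increases \cite{W,LW}. These play a role in the large deviations of Kac's system \cite{H2,BBBC}. To our knowledge, no uniqueness or stability theorem is known for them.

In this work we solve both problems for isotropic solutions. We show that the flow is order preserving and non--expansive for the transport distance with cost $\big||v|^2-|w|^2\big|$. If energy is created, the distance grows by at most the total variation of the difference of the two energy profiles (Theorem \ref{th:main}). As a consequence we classify all isotropic solutions of locally bounded energy (Theorem \ref{th:class}). At fixed energy we obtain exponential contraction, with constants depending only on the dimension (Theorem \ref{th:exp}). Isotropy is essential to our argument, and we make no claim for general data (see Remark \ref{rem:iso}).

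The main observation concerns one collision between two particles with independent, uniformly distributed directions. Faster particles collide more often, which seems to rule out any monotone coupling. We show that this effect is compensated by the way energy is redistributed (Proposition \ref{prop:kernel}). It follows that the difference of the tail functions of two solutions satisfies the forward equation of a Markov jump process. This process comes down from infinity, and the creation of energy is the entrance of mass from infinity. The same observation shows that the lattice model of Gaspard and Gilbert \cite{GG1,GG2} is attractive, and yields bounds on its steady states that are uniform in the size of the system (Theorem \ref{th:GG}).

Several of our tools have close precedents. Norris \cite{N} represents the difference of two solutions through the equation linearized around their average, which leads to a branching process with signs. We use the same linearization; the new point is that no negative sign appears once it is written for tail functions. Distances built from tail functions were used for coagulation equations in \cite{FL}. The comparison principle of \cite{GPV} is a pointwise one for a linear equation in which one argument of the collision operator is frozen, and it does not compare two nonlinear solutions. The inequalities in Proposition \ref{prop:kernel} are continuous versions of the attractiveness conditions of Gobron and Saada \cite{GS}, and the passage from order to contraction is in the spirit of \cite{CT}. Attractiveness of energy exchange models with constant collision rate was used in \cite{FGHS}. For energy--dependent rates, spectral gaps were studied in \cite{GKS,S} and steady states of a related model in \cite{LY}.

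\medskip

\noindent{\bf Outline of the paper}.
Section \ref{sec:boltz} states the results on the Boltzmann equation. Section \ref{sec:mono} states the monotonicity property and its consequences for the Gaspard--Gilbert model. The collision kernel is computed in Section \ref{sec:kernel}, and the auxiliary jump process is studied in Section \ref{sec:jump}. Sections \ref{sec:p1}--\ref{sec:p4} contain the proofs of the four theorems.

\section{The isotropic Boltzmann equation}\label{sec:boltz}

\subsection{Solutions and notation}
Fix $n\geq2$. Let $d\omega$ be the uniform probability measure on the unit sphere of $\R^n$, and let $\kappa:=\int|\omega_1|\,d\omega$. A collision with impact direction $\omega$ changes the velocities $v,v_*$ into
\[
v'=v-\big((v-v_*)\cdot\omega\big)\omega\,,\qquad v_*'=v_*+\big((v-v_*)\cdot\omega\big)\omega\,.
\]

\begin{definition}
A \emph{solution} is a weakly continuous family $(f_t)_{t\geq0}$ of probability measures on $\R^n$, with locally bounded energy $\cE(t):=\int|v|^2f_t(dv)$, such that
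\begin{equation}\label{eq:B}
f_t(\varphi)=f_0(\varphi)+\int_0^t ds\iiint\big[\varphi(v')-\varphi(v)\big]\frac{|(v-v_*)\cdot\omega|}{\kappa}\,d\omega\,f_s(dv)f_s(dv_*)
\end{equation}
for every bounded continuous $\varphi$. It is \emph{conservative} if $\cE$ is constant, and \emph{isotropic} if each $f_t$ is invariant under orthogonal transformations.
\end{definition}

The total collision rate in \eqref{eq:B} is $|v-v_*|$. Hence \eqref{eq:B} extends to bounded Borel functions, and $t\mapsto f_t$ is locally Lipschitz in total variation.

We use one result from the literature, and only for the existence part of Theorem \ref{th:class}: every probability measure of finite energy is the initial datum of a unique conservative solution \cite{LM1}. By uniqueness, this solution is isotropic if its datum is.

An isotropic measure $f$ is determined by the law $\mu$ of $|v|^2$, or by the tail function $F(y):=\mu((y,\infty))$. Its energy is $\int_0^\infty F$. For two isotropic measures we write $f\preceq\tilde f$ if $F\leq\tilde F$, and we set
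\[
\dd(f,\tilde f):=\int_0^\infty|F(y)-\tilde F(y)|\,dy=\inf\E\big||v|^2-|\tilde v|^2\big|\,,
\]
where the infimum is over couplings of $f$ and $\tilde f$. The distance $\dd$ metrizes weak convergence together with convergence of the energy, and it dominates the square of the quadratic Wasserstein distance. A tilde always marks the objects attached to $\tilde f$.

\subsection{Some examples}
Centered Maxwellians and $\delta_0$ are stationary isotropic solutions. By Theorem \ref{th:main}, they can be used as upper and lower barriers for conservative solutions.

Non--conservative solutions arise by the mechanism found in \cite{W}. One gives a very large speed to a very small fraction of the particles, keeping their total contribution to the energy fixed. In the limit these particles are invisible in the initial datum, but they hand their energy over to the gas immediately.

\subsection{Main results}

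\begin{TheoremA}[Comparison and contraction]\label{th:main}
Let $f$ and $\tilde f$ be isotropic solutions.
\begin{itemize}
\item[(i)] The energies $\cE$ and $\tilde\cE$ are nondecreasing and left--continuous.
\item[(ii)] Put $D:=\cE-\tilde\cE$, and let $\sigma$ be the signed measure with $\sigma([0,t))=D(t)-D(0)$. Then, for all $t\geq0$,
\begin{equation}\label{eq:main}
\int_0^\infty(F_t-\tilde F_t)_+\,dy\leq\int_0^\infty(F_0-\tilde F_0)_+\,dy+\sigma^+([0,t))\,.
\end{equation}
Consequently $\dd(f_t,\tilde f_t)\leq\dd(f_0,\tilde f_0)+|\sigma|([0,t))$.
\item[(iii)] In particular, if both solutions are conservative, then $t\mapsto\dd(f_t,\tilde f_t)$ is nonincreasing, and $f_0\preceq\tilde f_0$ implies $f_t\preceq\tilde f_t$ for all $t\geq0$.
\end{itemize}
\end{TheoremA}

Monotonicity of the energy is known \cite{MW,Lu}, and we recover it along the way. The theorem is proved in Section \ref{sec:p1}.

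\begin{TheoremA}[Classification of isotropic solutions]\label{th:class}
Let $f_0$ be an isotropic probability measure of finite energy. Let $\cE:[0,\infty)\to[0,\infty)$ be nondecreasing and left--continuous, with $\cE(0)=\int|v|^2f_0(dv)$. Then there is exactly one isotropic solution with initial datum $f_0$ and energy $\cE$.
\end{TheoremA}

By Theorem \ref{th:main}, this list contains all isotropic solutions, and the conservative one is the smallest of them for the order $\preceq$. Theorem \ref{th:class} is proved in Section \ref{sec:p2}.

\begin{TheoremA}[Exponential contraction]\label{th:exp}
There are $C,c>0$, depending only on $n$, such that any two conservative isotropic solutions with the same energy $\cE>0$ satisfy
\[
\dd(f_t,\tilde f_t)\leq Ce^{-c\sqrt{\cE}\,t}\,\dd(f_0,\tilde f_0)\,,\qquad t\geq0\,.
\]
\end{TheoremA}

No entropy, regularity or higher moment of the data is involved. The proof is in Section \ref{sec:p3}.

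\begin{remark}\label{rem:iso}
Theorem \ref{th:main}--(iii) is false without isotropy. A Dirac mass at a unit vector and the uniform measure on the unit sphere give the same law to $|v|^2$, but only the first is stationary. A contraction theorem for general data would need a different distance.
\end{remark}

\section{Monotonicity of energy exchanges}\label{sec:mono}

Given $a,b\geq0$, let $v$ and $v_*$ be independent and uniform on the spheres of radii $\sqrt a$ and $\sqrt b$. The \emph{exchange kernel} is the finite measure on $[0,a+b]$ given by
\[
Q(a,b;A):=\E\int\1_A(|v'|^2)\,\frac{|(v-v_*)\cdot\omega|}{\kappa}\,d\omega\,.
\]
Its mass is
\begin{equation}\label{eq:Lambda}
\Lambda(a,b)=\E|v-v_*|\leq\sqrt{a+b}\,.
\end{equation}
The rates at which the first energy crosses the level $y$, downwards and upwards, are
\[
H(a,b;y):=Q(a,b;[0,y])\quad(y\leq a)\,,\qquad G(a,b;y):=Q(a,b;(y,\infty))\quad(y\geq a)\,.
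\]
From now on $p:=(n-1)/2$, and $B$ is the square of one coordinate of a uniform unit vector of $\R^n$.

\begin{Proposition}[Monotonicity of a collision]\label{prop:kernel}
We have
\begin{equation}\label{eq:HG}
H(a,b;y)=a^{\frac12-p}\,\E\big[(y-bB)_+^p\big]\,,\qquad
G(a,b;y)=\sqrt b\;\E\Big[\Big(1-\frac{y-a(1-B)}{b}\Big)_+^p\Big]\,,
\end{equation}
with $H=0$ if $a=0$ and $G=0$ if $b=0$. For fixed $y$, on their respective domains, $H$ is nonincreasing in $a$ and in $b$, while $G$ is nondecreasing in $a$ and in $b$.
\end{Proposition}

The proof is in Section \ref{sec:kernel}.

The kernel $Q$ also defines the Gaspard--Gilbert process \cite{GG1,GG2}, which models rarely colliding disks ($n=2$) or balls ($n=3$) confined to the cells of a lattice. Let $V$ be a finite connected graph with symmetric positive edge weights $w_{xz}$. The state is $\eta\in[0,\infty)^V$. For each edge $\{x,z\}$, the pair $(\eta_x,\eta_z)=(a,b)$ jumps to $(a',a+b-a')$ at rate $w_{xz}Q(a,b;da')$.

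Each site $x$ of a subset $\partial\subset V$ is in contact with a reservoir at temperature $\theta_x>0$. This means that $\eta_x=a$ jumps to $a'$ at rate $\E\,Q(a,\theta_x\xi;da')$, where $\xi$ has the Gamma law with shape $n/2$ and scale $1$. We call $\gamma_\vartheta$ the law of $\vartheta\xi$, which is the law of $|v|^2$ under a Maxwellian.

\begin{TheoremA}[Attractiveness of the Gaspard--Gilbert process]\label{th:GG}
$\,$
\begin{itemize}
\item[(i)] The processes with all initial conditions and all temperatures can be built on one probability space so that $\eta_t$ is a nondecreasing function of $\eta_0$ and of $\theta$. For equal temperatures, the $\ell^1$ distance between any two of them is nonincreasing in time.
\item[(ii)] If $\partial\neq\emptyset$, there is a unique stationary measure $\nu_\theta$, and the process converges to it in law from every initial condition. It is stochastically nondecreasing in $\theta$, and
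\[
\gamma_{\min\theta}^{\otimes V}\leq\nu_\theta\leq\gamma_{\max\theta}^{\otimes V}
\]
in the stochastic order.
\item[(iii)] Suppose that the reservoirs form two nonempty groups, at temperatures $\theta_+$ and $\theta_-$. Then the stationary heat current from the first group to the second is nondecreasing in $\theta_+$ and nonincreasing in $\theta_-$.
\end{itemize}
\end{TheoremA}

Item (ii) gives exponential tails for the energies, uniformly in $V$. Item (iii) says that the model has no negative differential thermal resistance. The proof is in Section \ref{sec:p4}.

\section{The exchange kernel and its derivative}\label{sec:kernel}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
Write $v\cdot\omega=\sqrt a\,u$ and $v_*\cdot\omega=\sqrt b\,u_*$. The variables $u,u_*$ are independent, with density proportional to $(1-u^2)^{p-1}$ on $[-1,1]$, and
\[
|v'|^2=a(1-u^2)+bu_*^2\,.
\]
In particular $Q$ has no atoms. Since $|v'|^2$ does not depend on the sign of $u$, we may average the rate $|\sqrt a\,u-\sqrt b\,u_*|$ over this sign. This replaces it by $\max(\sqrt a|u|,\sqrt b|u_*|)$. On the event $|v'|^2\leq y\leq a$, the maximum is $\sqrt a|u|$. The change of variable $r=1-u^2$ gives
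\[
\kappa^{-1}\,\E\big[|u|\,\1(1-u^2\leq s)\big]=s^p\,,\qquad 0\leq s\leq1\,.
\]
Taking $s=(y-bu_*^2)_+/a$ we obtain the formula for $H$.

Exchanging the two particles shows that
\begin{equation}\label{eq:sym}
G(a,b;y)=H(b,a;a+b-y)\,,\qquad a\leq y\leq a+b\,,
\end{equation}
which gives the formula for $G$. Both sides of that formula vanish for $y\geq a+b$. The monotonicity of $H$ follows from $p\geq\frac12$. That of $G$ follows from $y-a(1-B)\geq0$.
\end{proof}

For $y>0$, the net rate at which the first energy passes above $y$ is
\[
j(a,b;y):=G(a,b;y)\1_{a\leq y}-H(a,b;y)\1_{a>y}\,.
\]
We put $S(a,b;y):=j(a,b;y)+j(b,a;y)$.

\begin{Lemma}\label{lem:k}
There is a Borel function $k\geq0$ such that, for $a,b\geq0$ and $y>0$,
\begin{equation}\label{eq:S}
S(a,b;y)=S(0,b;y)+\int_0^ak(x,b;y)\,dx-\Lambda(y,b)\1_{a>y}\,.
\end{equation}
Moreover, for $a>0$ and with constants depending only on $n$:
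\begin{itemize}
\item[(a)] $k(a,b;y)=0$ for $y>a+b$, and $\int_0^\infty k(a,b;y)\,dy=\Lambda(a,b)$;
\item[(b)] $k(a,b;y)\geq c\,a^{-1/2}$ for $b\leq y\leq a/2$;
\item[(c)] $\int_0^Rk(a,b;y)\,dy\leq CR\,a^{-1/2}$ for $R\leq a/2$;
\item[(d)] $\int_{a+h}^\infty k(a,b;y)\,dy\geq b^{\frac12-p}\,\E[(1-B)(b-h-aB)_+^p]$ for $b,h>0$.
\end{itemize}
\end{Lemma}

\begin{proof}
By \eqref{eq:HG}, the function $a\mapsto S(a,b;y)$ is locally absolutely continuous except for one jump at $a=y$. This jump equals $-H(y,b;y)-G(y,b;y)=-\Lambda(y,b)$. Away from it, the derivative is $k=k_1+k_2+k_3+k_4$, where
\begin{align*}
k_1&:=-\1_{y<a}\,\partial_aH(a,b;y)=\1_{y<a}\,(p-\tfrac12)\,H(a,b;y)/a\,,\\
k_2&:=\1_{y\geq a}\,\partial_aG(a,b;y)=\1_{y\geq a}\,p\,b^{\frac12-p}\,\E\big[(1-B)\big(b-y+a(1-B)\big)_+^{p-1}\big]\,,\\
k_3&:=-\1_{y<b}\,\partial_aH(b,a;y)=\1_{y<b}\,p\,b^{\frac12-p}\,\E\big[B(y-aB)_+^{p-1}\big]\,,\\
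k_4&:=\1_{y\geq b}\,\partial_aG(b,a;y)=\1_{y\geq b}\,a^{-\frac12}\,\E\Big[\tfrac12\big(1-\tfrac za\big)_+^p+p\,\tfrac za\big(1-\tfrac za\big)_+^{p-1}\Big]\,.
\end{align*}
Here $z:=y-b(1-B)$, which lies in $[0,y]$ when $y\geq b$. We use the conventions that $x_+^{p-1}=0$ for $x\leq0$, and that $k_2=k_3=0$ if $b=0$. All four terms are nonnegative and vanish for $y>a+b$. This proves \eqref{eq:S}.

We now integrate in $y$. First,
\[
\int(k_2+k_3)\,dy=b^{\frac12-p}\,\E[(b-aB)_+^p]=G(a,b;a)\,.
\]
Next, with $\rho:=(1-bB/a)_+$,
\[
\int k_1\,dy=\sqrt a\,\frac{p-\frac12}{p+1}\,\E[\rho^{p+1}]\,,\qquad
\int k_4\,dy=\sqrt a\,\E\Big[\rho^p-\frac{p-\frac12}{p+1}\rho^{p+1}\Big]\,.
\]
These two add up to $H(a,b;a)$, and (a) follows.

For (b), keep the first term of $k_4$ and use $z\leq a/2$. For (d), integrate $k_2$.

For (c), let $y\leq R\leq a/2$. Then $k_2=0$. Since $H\leq\sqrt a$ and $z\leq a/2$, we have $k_1+k_4\leq Ca^{-1/2}$. Finally, with $R':=R\wedge b$,
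\[
\int_0^Rk_3\,dy=b^{\frac12-p}\,\E\big[B(R'-aB)_+^p\big]\leq\sqrt{R'}\,\frac{R'}a\leq\frac R{\sqrt a}\,.\qedhere
\]
\end{proof}

\section{Preliminary estimates on an auxiliary jump process}\label{sec:jump}

Let $(m_t)_{t\in[0,T]}$ be a measurable family of probability measures on $[0,\infty)$, with means at most $\cE_*$. In this section, constants depend only on $n$ and $\cE_*$. For $a,y>0$ define
\begin{gather*}
K_t(a,y):=\int k(a,b;y)\,m_t(db)\,,\qquad \lambda_t(a):=\int\Lambda(a,b)\,m_t(db)\,,\\
\cL_t\varphi(a):=\int_0^\infty K_t(a,y)\big[\varphi(y)-\varphi(a)\big]dy\,.
\end{gather*}
By Lemma \ref{lem:k}, \eqref{eq:Lambda} and Markov's inequality,
\begin{align}
&\int_0^\infty K_t(a,y)\,dy=\lambda_t(a)\leq\sqrt{a+\cE_*}\,,\label{eq:K1}\\
&K_t(a,y)\geq c\,a^{-1/2}&&\text{for }2\cE_*\leq y\leq a/2\,,\label{eq:K2}\\
&\int_0^RK_t(a,y)\,dy\leq CR\,a^{-1/2}&&\text{for }R\leq a/2\,.\label{eq:K3}
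\end{align}

Let $Y$ be the jump process on $(0,\infty)$ with generators $\cL_t$. We write $\E_{s,a}$ for the expectation when $Y_s=a$, and $P_{s,t}\varphi(a):=\E_{s,a}[\varphi(Y_t)]$. The operator $P_{s,t}$ is the sum of the Dyson--Phillips series
\[
P^{(0)}_{s,t}\varphi(a)=e^{-\int_s^t\lambda_r(a)dr}\varphi(a)\,,\qquad
P^{(i+1)}_{s,t}\varphi(a)=\int_s^t e^{-\int_s^r\lambda_u(a)du}\int K_r(a,y)\,P^{(i)}_{r,t}\varphi(y)\,dy\,dr\,,
\]
whose terms are all positive operators.

\begin{Lemma}\label{lem:moments}
The process $Y$ does not explode. For $a>0$ and $0<t-s\leq1$,
\begin{equation}\label{eq:mom}
\E_{s,a}\big[\sqrt{Y_t}\big]\leq\frac C{t-s}\,,\qquad
\E_{s,a}\big[(1+Y_t)^{-1/2}\big]\leq(1+a)^{-1/2}+C(t-s)\,.
\end{equation}
\end{Lemma}

\begin{proof}
Let $V(a):=\sqrt a$. By Lemma \ref{lem:k}--(a), the upward jumps contribute to $\cL_tV(a)$ at most
\[
\int\big(\sqrt{a+b}-\sqrt a\big)\sqrt{a+b}\;m_t(db)\leq\cE_*\,.
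\]
For $a\geq8\cE_*$, by \eqref{eq:K2}, the jumps into $[a/4,a/2]$ contribute at most $-ca$. Hence $\cL_tV(a)\leq C-ca$ for all $a>0$.

The jump rates are bounded on bounded sets. Stopping $Y$ when it first exceeds a large level, we conclude that it does not explode and that $\int_s^t\E_{s,a}[Y_r]\,dr<\infty$. Since $\int K_t(a,y)|V(y)-V(a)|\,dy\leq C(1+a)$, Dynkin's formula then holds without stopping. So $u(t):=\E_{s,a}[\sqrt{Y_t}]$ is absolutely continuous and satisfies $u'\leq C-cu^2$. This gives the first bound, whatever the initial value.

For the second, split $\int K_t(a,y)(1+y)^{-1/2}dy$ at $y=a/2$. The part $y\geq a/2$ is bounded by \eqref{eq:K1}. The part $y\leq a/2$ is bounded by \eqref{eq:K3} and a dyadic decomposition. Thus $\cL_t$ applied to $(1+a)^{-1/2}$ is bounded above by a constant.
\end{proof}

The next lemma says that there is only one way for $Y$ to enter from infinity.

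\begin{Lemma}\label{lem:infty}
Let $\varphi:(0,\infty)\to[0,1]$ be Borel and put $\varphi_t:=P_{t,T}\varphi$. Then $\varphi_t(\infty):=\lim_{a\to\infty}\varphi_t(a)$ exists for $t<T$. The convergence is uniform on compact subsets of $[0,T)$, and the limit is continuous in $t$.
\end{Lemma}

\begin{proof}
It is enough to show that, for each $t_0<T$, $\varphi_t(a)$ has a limit as $(t,a)\to(t_0,\infty)$. Let $\Delta$ be the difference between its upper and lower limits. Take $\tau>0$ small, and put $s:=t_0+2\tau$ and $s':=t_0+3\tau$. Start $Y$ from any $(t,a)$ with $|t-t_0|\leq\tau$ and $a\geq\tau^{-2}$.

By \eqref{eq:mom} there is $M$, independent of $\tau$, such that
\[
Y_s\in J:=[M^{-1}\tau^{-2},M\tau^{-2}]
\]
with probability at least $1/2$. Let $I:=[\tau^{-2}/(4M),\tau^{-2}/(2M)]$. By \eqref{eq:K1} and \eqref{eq:K2}, for small $\tau$ we have $\lambda_r\leq C/\tau$ on $I\cup J$, and $K_r\geq c\tau$ on $J\times I$. Keeping only the term $P^{(1)}_{s,s'}$ of the series, we see that the law of $Y_{s'}$ dominates $c\tau^2\1_I(y)\,dy$. This measure has a mass $c_0>0$ that does not depend on $\tau$.

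Again by \eqref{eq:mom}, the probability that $Y_{s'}<1/\tau$ is at most $C\sqrt\tau$. For two starting points $(t,a)$ and $(t',a')$ as above, we therefore get
\[
|\varphi_t(a)-\varphi_{t'}(a')|\leq(1-c_0)\sup_{y,y'\geq1/\tau}|\varphi_{s'}(y)-\varphi_{s'}(y')|+C\sqrt\tau\,.
\]
Letting $\tau\to0$ gives $\Delta\leq(1-c_0)\Delta$, so $\Delta=0$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:p1}

Fix $T>0$ and let $\cE_*$ bound both energies on $[0,T]$. Constants may now depend also on $T$. We put $W_t:=F_t-\tilde F_t$, and use the notation of Section \ref{sec:jump} with
\[
m_t:=\tfrac12(\mu_t+\tilde\mu_t)\,.
\]

\subsection{A linear equation for the difference}
Taking $\varphi(v)=\1(|v|^2>y)$ in \eqref{eq:B} gives $\partial_tF_t(y)=\iint j(a,b;y)\,\mu_t(da)\mu_t(db)$. Since $\mu\otimes\mu-\tilde\mu\otimes\tilde\mu=(\mu-\tilde\mu)\otimes m+m\otimes(\mu-\tilde\mu)$, we obtain
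\[
\partial_tW_t(y)=\iint S(a,b;y)\,(\mu_t-\tilde\mu_t)(da)\,m_t(db)\,.
\]
We insert \eqref{eq:S}. The term $S(0,b;y)$ drops out because $\mu_t-\tilde\mu_t$ has mass zero. Fubini's theorem applies because $\int_0^ak(x,b;y)\,dx\leq C(\sqrt a+\sqrt b+\sqrt y)$. The result is
\begin{equation}\label{eq:forward}
\partial_tW_t(y)=\int_0^\infty W_t(a)K_t(a,y)\,da-\lambda_t(y)W_t(y)\,,\qquad y>0\,,
\end{equation}
in time--integrated form. This is the forward equation of $Y$.

For $R\geq1$ and bounded $g$, define the flux into $(0,R]$ and the flux out of it by
\[
I_R(s,g):=\int_R^\infty\! da\,W_s(a)\int_0^R\! K_s(a,y)g(y)\,dy\,,\qquad
O_R(s,g):=\int_0^R\! da\,W_s(a)\int_R^\infty\! K_s(a,y)g(y)\,dy\,.
\]
Both converge absolutely, uniformly in $s$ for fixed $R$, by \eqref{eq:K1} and \eqref{eq:K3}.

Let $g_s$ be either the constant $1$ or the function $\varphi_s$ of Lemma \ref{lem:infty}. In both cases $s\mapsto g_s(a)$ is absolutely continuous and $\partial_sg_s=-\cL_sg_s$. The product rule and \eqref{eq:forward} give
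\begin{equation}\label{eq:flux}
\int_0^RW_tg_t\,dy-\int_0^RW_0g_0\,dy=\int_0^t\big[I_R(s,g_s)-O_R(s,g_s)\big]ds\,.
\end{equation}

\subsection{Bounds on the fluxes and proof of Item (i)}
We claim that
\begin{equation}\label{eq:out}
|O_R(s,g)|\leq CR^{-1/2}\|g\|_\infty\,.
\end{equation}
By Lemma \ref{lem:k}--(a), the left side is at most
\[
\|g\|_\infty\int m_s(db)\int_{(R-b)_+}^R(F_s+\tilde F_s)(a)\sqrt{a+b}\,da\,.
\]
If $b\leq R/2$, then $F_s+\tilde F_s\leq4\cE_*/R$ on the interval of integration, so the inner integral is at most $CbR^{-1/2}$. If $b>R/2$, it is at most $2\cE_*\sqrt{3b}\leq CbR^{-1/2}$. This proves \eqref{eq:out}.

Apply \eqref{eq:flux} with $g=1$ to the pair of solutions $(f,\delta_0)$. For this pair $W=F\geq0$ and $m_s\geq\frac12\delta_0$. Lemma \ref{lem:k}--(b) with $b=0$, together with \eqref{eq:out}, gives for $t_1<t_2\leq T$
\begin{equation}\label{eq:energy}
\int_0^R(F_{t_2}-F_{t_1})\,dy\geq c\int_{t_1}^{t_2}ds\;R\int_{2R}^\infty F_s(a)\frac{da}{\sqrt a}-CR^{-1/2}\,.
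\end{equation}
Letting $R\to\infty$ shows that $\cE$ is nondecreasing. It is lower semicontinuous because $f_t$ is weakly continuous, so it is left--continuous. This is Item (i).

We return to the pair $(f,\tilde f)$ and set
\[
Z_R(s):=R\int_R^\infty(F_s+\tilde F_s)(a)\frac{da}{\sqrt a}\,.
\]
The left side of \eqref{eq:energy} is at most $\cE_*$, and the same inequality holds for $\tilde f$. Hence
\begin{equation}\label{eq:Z}
\sup_{R\geq2}\int_0^TZ_R(s)\,ds<\infty\,.
\end{equation}
Finally, for $0<\delta\leq1$,
\begin{equation}\label{eq:in}
\int_R^\infty da\,|W_s(a)|\int_0^{\delta R}K_s(a,y)\,dy\leq C\delta\,Z_R(s)\,.
\end{equation}
This follows from \eqref{eq:K3} where $a\geq2\delta R$. In the remaining range we have $\delta>1/2$ and $R<a<2R$, and \eqref{eq:K1} applies.

\subsection{A representation formula}

\begin{Proposition}\label{prop:rep}
For every Borel $\varphi:(0,\infty)\to[0,1]$, with $\varphi_t:=P_{t,T}\varphi$,
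\begin{equation}\label{eq:rep}
\int_0^\infty W_T\,\varphi\,dy=\int_0^\infty W_0\,\varphi_0\,dy+\int_{[0,T)}\varphi_t(\infty)\,\sigma(dt)\,.
\end{equation}
In particular, if $\cE-\tilde\cE$ is constant, then $W_T=W_0P_{0,T}$.
\end{Proposition}

\begin{proof}
Put $D_R(s):=\int_0^RW_s\,dy$. By \eqref{eq:flux} with $g=1$, we have $D_R'=I_R(\cdot,1)-O_R(\cdot,1)$. By \eqref{eq:out}, \eqref{eq:Z} and \eqref{eq:in}, the variation of $D_R$ on $[0,T]$ is bounded uniformly in $R\geq2$. Moreover $D_R(s)\to D(s)$ for every $s$.

Fix $t<T$. For $s\leq t$, \eqref{eq:in} gives
\[
\big|I_R(s,\varphi_s)-\varphi_s(\infty)I_R(s,1)\big|\leq C\Big(\delta+\sup_{y\geq\delta R}|\varphi_s(y)-\varphi_s(\infty)|\Big)Z_R(s)\,.
\]
Integrate over $s\in[0,t]$, let $R\to\infty$ and then $\delta\to0$. By Lemma \ref{lem:infty} and \eqref{eq:Z}, the integral tends to zero. Thus \eqref{eq:flux} and \eqref{eq:out} yield
\[
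\int_0^RW_t\varphi_t\,dy-\int_0^RW_0\varphi_0\,dy=\int_0^t\varphi_s(\infty)\,dD_R(s)+o(1)\,,\qquad R\to\infty\,.
\]
The function $s\mapsto\varphi_s(\infty)$ is continuous on $[0,t]$. By Helly's convergence theorem, the right side tends to the Riemann--Stieltjes integral of this function against $D$. Since $D$ is left--continuous, this integral is $\int_{[0,t)}\varphi_s(\infty)\,\sigma(ds)$.

It remains to let $t\uparrow T$. We have $F_t\to F_T$ pointwise and, by Item (i), $\int F_t\to\int F_T$. By Scheff\'e's lemma $F_t\to F_T$ in $L^1$, and the same holds for $\tilde F$. Also $\varphi_t\to\varphi$ pointwise and boundedly, by \eqref{eq:K1}. This gives \eqref{eq:rep}.
\end{proof}

\subsection{Proof of Items (ii) and (iii)}
Take $\varphi=\1(W_T>0)$ in \eqref{eq:rep}. Since $0\leq\varphi_t\leq1$, we obtain \eqref{eq:main} at time $T$. Adding the same inequality with $f$ and $\tilde f$ exchanged gives the bound on $\dd$. For conservative solutions $\sigma=0$. Item (iii) follows, because tail functions are right--continuous and any time can be taken as the initial one. \qed

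\section{Proof of Theorem \ref{th:class}}\label{sec:p2}

Uniqueness is the case $f_0=\tilde f_0$, $\sigma=0$ of Theorem \ref{th:main}--(ii), whose proof only uses the solutions on $[0,T]$. It therefore suffices to construct a solution on a bounded interval $[0,T]$. Put $\cE_*:=\cE(T)$ and let $N>2\cE_*$. Following the idea of \cite{W,LW}, we inject energy through a few fast particles.

Define $f^N$ by starting from $f_0$ and following the conservative flow between the times $i/N$. At time $i/N$, with probability $\delta_i$, replace the energy $x$ of a particle by $x\vee N$, keeping the measure isotropic. This adds to the current tail function $F$ the nonnegative function
\[
\iota_i:=\delta_i\,(1-F)\1_{[0,N)}\,,\qquad\text{with}\quad\int\iota_i\,dy\geq\delta_i(N-\cE_*)\,.
\]
We choose $\delta_i\in[0,1]$ so that $\int\iota_i\,dy=\cE(i/N)-\cE((i-1)/N)$. Then $f^N_t$ has energy $\cE(\lfloor Nt\rfloor/N)$, and $\sum_i\delta_i\leq\cE_*/(N-\cE_*)$.

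It follows that $f^N$ satisfies \eqref{eq:B} up to an error $O(\|\varphi\|_\infty/N)$, and that $\|f^N_t-f^N_s\|_{TV}\leq C|t-s|+C/N$. The energy bound gives tightness. By the Arzel\`a--Ascoli argument, along a subsequence $f^N_t$ converges weakly for every $t\in[0,T]$ to a weakly continuous isotropic family $f_t$. For bounded continuous $\varphi$, the collision integrand in \eqref{eq:B}, once integrated in $\omega$, is continuous in $(v,v_*)$ and grows at most linearly. The energy bound allows us to pass to the limit, so $f$ is a solution.

We now identify its energy. Fix $t\in(0,T]$ and $s<t$ with $t-s\leq1$. Let $P$ be the transition operators associated with $m_r=\frac12(\mu^N_r+\delta_0)$. Applying Proposition \ref{prop:rep} to the pair $(f^N,\delta_0)$ between consecutive injections gives
\[
F^N_t=F^N_sP_{s,t}+\sum_{i:\,s<i/N\leq t}\iota_iP_{i/N,t}\,.
\]
By \eqref{eq:mom} and Markov's inequality,
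\[
\int_R^\infty F^N_t\,dy\leq\frac{C}{(t-s)\sqrt R}+\cE(t)-\cE\big(\lfloor Ns\rfloor/N\big)\,.
\]
Let $N\to\infty$, then $R\to\infty$, then $s\uparrow t$. By left--continuity of $\cE$, the right side tends to zero. Since $F^N_t\to F_t$ almost everywhere and boundedly, we conclude that
\[
\int_0^\infty F_t\,dy=\lim_N\cE\big(\lfloor Nt\rfloor/N\big)=\cE(t)\,.
\]
This completes the proof. \qed

\section{Proof of Theorem \ref{th:exp}}\label{sec:p3}

Rescaling velocities by $\cE^{-1/2}$ and time by $\cE^{1/2}$, we may assume $\cE=1$. We take $\cE_*=1$, so all constants depend only on $n$.

\smallskip

$\bullet$ {\bf Step 1}. Proposition \ref{prop:rep} for the pair $(f,\delta_0)$ shows that $F_t$ is the density of the corresponding jump process at time $t$, when it starts with density $F_0$. By \eqref{eq:mom}, for $t\geq1$,
\[
\int x^{3/2}\mu_t(dx)=\frac32\int_0^\infty\sqrt y\,F_t(y)\,dy\leq C\,.
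\]
Hence there is $M$ with $\int_{x>M}x\,\mu_t(dx)\leq1/4$. The mean of $\mu_t$ is $1$, so $\mu_t([1/2,M])\geq1/(4M)$. The same holds for $\tilde\mu_t$, and thus for $m_t=\frac12(\mu_t+\tilde\mu_t)$. From now on $Y$ is the process associated with this $m_t$.

\smallskip

$\bullet$ {\bf Step 2}. Let $t\geq1$ and $a\leq8$. Apply Lemma \ref{lem:k}--(d) with $h=1/4$ and $b\in[1/2,M]$, keeping only the event $B\leq1/64$. Together with Lemma \ref{lem:k}--(a) and Step 1, this shows that $Y$ jumps from $a$ into $[a+1/4,a+M]$ at rate at least $c$.

\smallskip

$\bullet$ {\bf Step 3}. Let $s\geq1$. By \eqref{eq:mom} there is $M'\geq8+M$ such that $Y_{s+1}\leq M'$ with probability at least $1/2$, whatever the value of $Y_s$. From there, at most $32$ jumps as in Step 2 bring the process into $[8,M']$. By \eqref{eq:K2}, it then jumps into $[2,4]$ with a rate density bounded below. Along such a path the total jump rate is at most $\sqrt{M'+1}$. Requiring these jumps, and no others, during $[s+1,s+2]$, we obtain
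\[
P_{s,s+2}(a,dy)\geq c\,\1_{[2,4]}(y)\,dy\,,\qquad a>0\,.
\]

\smallskip

By Proposition \ref{prop:rep} we have $W_{s+2}=W_sP_{s,s+2}$. Since the energies are equal, $\int W_s\,dy=0$. Doeblin's argument gives $\|W_{s+2}\|_{L^1}\leq(1-2c)\|W_s\|_{L^1}$ for $s\geq1$. The norm $\|W_t\|_{L^1}$ is nonincreasing by Theorem \ref{th:main}, and the claim follows. \qed

\section{A coupling and the proof of Theorem \ref{th:GG}}\label{sec:p4}

For $r>0$ define $\Psi_r(a,b):=(a',b')$ by
\[
a':=\min\{y\geq a:\,G(a,b;y)\leq r\}\,,\qquad b':=a+b-a'\,.
\]
This map transfers energy from the second coordinate to the first. It does nothing if $r\geq\sqrt{a+b}$. For $y\geq a$, the set of $r$ such that $a'>y$ has Lebesgue measure $G(a,b;y)$.

\begin{Lemma}\label{lem:psi}
Each $\Psi_r$ is order preserving and non--expansive in $\ell^1$. If $b<\tilde b$, then the first coordinate of $\Psi_r(a,\tilde b)$ is strictly larger than that of $\Psi_r(a,b)$ for a set of $r$ of positive measure.
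\end{Lemma}

\begin{proof}
Let $(a,b)\leq(\tilde a,\tilde b)$. By Proposition \ref{prop:kernel}, $G(a,b;\tilde a')\leq G(\tilde a,\tilde b;\tilde a')\leq r$, so $a'\leq\tilde a'$. By \eqref{eq:sym}, $b'=\max\{z\in[0,b]:H(b,a;z)\leq r\}$. Since $H(\tilde b,\tilde a;b')\leq H(b,a;b')\leq r$, we get $b'\leq\tilde b'$.

Non--expansiveness follows as in \cite{CT}. For $X,X'\in[0,\infty)^2$, monotonicity and conservation of the sum give
\[
\|(\Psi_rX-\Psi_rX')_+\|_1\leq\|\Psi_r(X\vee X')-\Psi_rX'\|_1=\|(X-X')_+\|_1\,.
\]

For the last claim, \eqref{eq:HG} shows that $G(a,b;a)<G(a,\tilde b;a)$. For $r$ strictly between these two numbers, $\Psi_r$ moves $(a,\tilde b)$ and fixes $(a,b)$.
\end{proof}

\subsection{Proof of Item (i)}
To each ordered pair $(x,z)$ of neighbors attach a Poisson process of marks $(t,r)$ with intensity $w_{xz}\,dt\,dr$. At such a mark, apply $\Psi_r$ to $(\eta_x,\eta_z)$.

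To each $x\in\partial$ attach two Poisson processes of marks $(t,r,\xi)$ with intensity $dt\,dr\,\gamma_1(d\xi)$. At a mark of the first, apply $\Psi_r$ to $(\eta_x,\theta_x\xi)$. At a mark of the second, apply it to $(\theta_x\xi,\eta_x)$. In both cases discard the coordinate of the reservoir.

If the total energy is $U$, then both the rate of the marks that have an effect and the mean rate of increase of $U$ are at most $C(1+\sqrt U)$. So there is no explosion. By \eqref{eq:sym} the resulting process has the required jump rates. Item (i) follows from Lemma \ref{lem:psi}. In particular the process, and the pair formed by two coupled copies, depend continuously on their initial conditions.

\subsection{Proof of Item (ii)}
Collisions leave the product of two equal Maxwellians invariant. Therefore $\gamma_\vartheta^{\otimes V}$ is stationary when all temperatures equal $\vartheta$.

Let $\eta^0_t$ be the process started from $0$. By Item (i), its law increases with $t$ and with $\theta$, and is dominated by $\gamma_{\max\theta}^{\otimes V}$. So it converges to a stationary measure $\nu_\theta$, which is nondecreasing in $\theta$.

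Let $\eta_t\geq\eta^0_t$ be the coupled process started from any $\eta$. The quantity $\|\eta_t-\eta^0_t\|_1$ is bounded and nonincreasing. We show that it tends to zero, by the classical argument on stationary couplings \cite[Chp.~VIII]{L}.

The pair $(\eta^0_t,\eta_t)$ is tight. Any limit of its Ces\`aro averages is the law of a stationary coupled process $\zeta_t\leq\zeta'_t$. Along this process $\|\zeta'_t-\zeta_t\|_1$ is stationary and nonincreasing, hence almost surely constant.

Let $x\in\partial$. If $\zeta_x<\zeta'_x$ had positive probability, then by the last part of Lemma \ref{lem:psi} the transfers from $x$ to its reservoir would decrease this distance at a positive rate. So $\zeta_x=\zeta'_x$ almost surely.

Now suppose that $\zeta_x=\zeta'_x$ almost surely at some site $x$, and let $z$ be a neighbor of $x$. If $\zeta_z<\zeta'_z$ had positive probability, then the transfers from $z$ to $x$ would create a difference at $x$ at a positive rate. Such a difference lasts for a positive time, which contradicts stationarity.

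Since the graph is connected, $\zeta=\zeta'$. Hence $\E\|\eta_t-\eta^0_t\|_1\to0$. This proves convergence and uniqueness. The two--sided bound follows from monotonicity in $\theta$.

\subsection{Proof of Item (iii)}
The mean rate at which a site of energy $a$ gives energy to a reservoir at temperature $\vartheta$ is
\[
q(a,\vartheta):=\E\int(a-a')\,Q(a,\vartheta\xi;da')\,.
\]
It is the integral, over the two kinds of marks, of the gain of the reservoir coordinate. By Lemma \ref{lem:psi} it is nondecreasing in $a$.

By Item (ii), all moments of $\nu_\theta$ are finite, and the stationary mean of the total energy does not change in time. Calling $\partial_\pm$ the two groups of sites, the heat current is therefore
\[
\sum_{x\in\partial_-}\nu_\theta\big(q(\eta_x,\theta_-)\big)=-\sum_{x\in\partial_+}\nu_\theta\big(q(\eta_x,\theta_+)\big)\,.
\]
Since $\nu_\theta$ is nondecreasing in $\theta$, the left side is nondecreasing in $\theta_+$ and the right side is nonincreasing in $\theta_-$. \qed

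\end{document}
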